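\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Fib}{\operatorname{Fib}}
\theoremstyle{plain}
\newtheorem*{teon}{Theorem}
\newtheorem*{corn}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\title[Closed geodesics in stationary spacetimes]{Closed geodesics in globally hyperbolic stationary spacetimes with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a globally hyperbolic spacetime of dimension at least three, with a compact Cauchy surface and a complete timelike Killing vector field, has infinitely many geometrically distinct closed geodesics if its fundamental group is finite or its dimension is at most four. This removes the hypothesis on Betti numbers from a theorem of Biliotti, Mercuri and Piccione. The proof also gives infinitely many closed geodesics for every Riemannian or reversible Finsler metric on a closed manifold of dimension at least two with finite fundamental group.
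\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An old problem asks whether every closed Riemannian manifold of dimension at least two carries infinitely many closed geodesics. Gromoll and Meyer \cite{GM} solved it for simply connected manifolds whose free loop space has unbounded Betti numbers. By Vigu\'e-Poirrier and Sullivan \cite{VPS}, this condition holds unless the rational cohomology ring is generated by one element. Among the remaining cases, the two-sphere was settled by Bangert and Franks \cite{Ban,Fra}, and generic metrics by Rademacher \cite{Rad}. Two recent preprints go much further. The one by OpenAI \cite{OAI} treats all Riemannian metrics on the standard spheres and, with the help of \cite{RT}, on closed three-manifolds. The one by Chen, Deng and Zhang \cite{CDZ} treats all Riemannian metrics on the compact rank one symmetric spaces. Both work modulo $2$ and use the symmetric metric to compute equivariant cohomology, so they do not cover, for instance, general rational homology spheres.

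Less is known in Lorentzian geometry. Masiello \cite{Mas} found one closed geodesic in standard stationary spacetimes with compact spatial factor. Biliotti, Mercuri and Piccione \cite{BMP} found infinitely many when the spacetime is simply connected and its free loop space has unbounded Betti numbers; see also \cite{JLP}. These two conditions are incompatible in dimensions three and four, where a simply connected compact Cauchy surface is a sphere. We show that the second condition is superfluous in every dimension. We count geodesics as in \cite{BMP}.

\begin{defin}
Let $\mathcal Y$ be a complete timelike Killing vector field. Two closed geodesics are \emph{geometrically distinct} if the flow of $\mathcal Y$ does not carry the image of one onto the image of the other.
\end{defin}

\begin{teon}
Let $(M,g)$ be a connected globally hyperbolic Lorentzian manifold of dimension at least $3$, with a complete timelike Killing vector field and a compact Cauchy surface. Suppose that $\pi_1(M)$ is finite, or that $\dim M\le4$. Then $M$ contains infinitely many geometrically distinct nonconstant closed geodesics.
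\end{teon}

The Riemannian problem is the special case of product spacetimes. The proof applies to Finsler metrics as well.

\begin{corn}
Every Riemannian metric, and every reversible Finsler metric, on a closed connected manifold of dimension at least $2$ with finite fundamental group has infinitely many closed geodesics with distinct images.
\end{corn}

Here is the argument in the Riemannian case, in dimension $n$. Suppose that there are finitely many closed geodesics, and fix a prime $p$. Count the cohomology classes mod $p$ of a sublevel that do not extend to the whole loop space and whose degree has the parity of $n-1$. This number is bounded, and it does not decrease when the level is multiplied by $p$. Hence it is maximal on arbitrarily long intervals. The same monotonicity holds for the sets obtained by attaching, at a critical level, only \emph{one orientation} of each geodesic. This forces the two orientations to be attached independently, which contradicts the way orientation reversal acts on the cohomology of the loop space. For $n\ge4$ the prime may be taken large, so torsion plays no role.

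In a stationary spacetime, closed geodesics are the critical points of a one-parameter family of nonreversible Finsler energies, the parameter being the conserved quantity of $\mathcal Y$. Sublevels may then carry long-lived classes, and the count above need not be bounded. We repair this by cutting the parameter interval and regluing the pieces algebraically.

Several ideas come from earlier work. A filling estimate independent of the degree, and the propagation of the maximum of a bounded count by doubling, are from \cite{OAI}. Smith inequalities were used in a related way by Shelukhin \cite{She} and by \c Cineli, Ginzburg and G\"urel \cite{CGG}. The proof of the filling estimate for based loops by a square of cutting parameters, and its transfer to free loops by Mayer--Vietoris, are from \cite{CDZ}. They rest on the coproduct of Goresky and Hingston \cite{GH} and extend the resonance theorem of Hingston and Rademacher \cite{HR}; see also \cite{COS}. We need these estimates in greater generality and prove them in full; no statement of \cite{OAI,CDZ} is assumed. The new ingredients are the count restricted by parity, the one-sided attachments, and the regluing.

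Section~\ref{sec:prel} collects the topological facts, and Section~\ref{sec:var} sets up the variational problem. The length estimates occupy Section~\ref{sec:length}. In Section~\ref{sec:count} we construct the counting function and study it under iteration. The Theorem is proved in Section~\ref{sec:proof}, and Section~\ref{sec:final} says what remains open.

\section{Preliminaries on the free loop space}\label{sec:prel}

Let $S$ be a closed manifold of dimension $n\ge2$, and let $\Lambda=H^1(\Sone,S)$. The circle acts on $\Lambda$, and so does the reversal $R\gamma(s)=\gamma(-s)$. We write $\gamma^{(N)}$ for the $N$-th iterate of $\gamma$. Unless otherwise stated, coefficients are in $\K=\mathbb F_p$, for a prime $p$ chosen in Proposition~\ref{prop:top}.

\subsection{Equivariant cochains}
Let $Y\subset\Lambda$ be $\Sone$-invariant. The singular chains of $\Sone$ form a graded commutative algebra acting on $C^*(Y)$. The simplex $\sigma(s)=s$ is a cycle with $\sigma^2=0$; call $\Delta$ its action. The complex
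\[\mathbf C(Y)=\big(C^*(Y)[U],\ d+U\Delta\big),\qquad\deg U=2,\]
computes $H^*_{\Sone}(Y)$ \cite{Jon}, and its reduction modulo $U$ is $C^*(Y)$. The same notation applies to pairs. We also put
\[\check{\mathbf C}(Y)=\mathbf C(Y)[U^{-1}]/\mathbf C(Y),\qquad Y'=\{\gamma\in\Lambda:\gamma^{(p)}\in Y\}.\]
Iteration identifies $Y'$ with the fixed set in $Y$ of the cyclic group $\Z_p\subset\Sone$.

\begin{lem}\label{lem:loc}
There is a natural $\K[U]$-linear chain map $\varphi:\mathbf C(Y)\to\big(C^*(Y')[U],d\big)$. If $Y$ is $\Z_p$-homotopy equivalent to a finite dimensional smooth $\Z_p$-manifold, possibly with boundary, then $\varphi$ becomes a quasi-isomorphism when $U$ is inverted.
\end{lem}

\begin{proof}
On the fixed set, $\sigma$ acts as the simplex $\sigma_p(s)=ps$ acts on $Y'$. This simplex has square zero and is a boundary mod $p$. Since $\Sone$ has no higher homology, we can solve $\partial\tau_{i+1}=\pm\tau_i\sigma_p$ inductively, with $\tau_0=1$ and $\tau_i\in C_{2i}(\Sone)$. With the appropriate signs, $\sum_iU^i\tau_i$ conjugates $d+U\sigma_p$ into $d$. Composing it with the restriction to the fixed set gives $\varphi$.

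Under the last hypothesis, $H^*_{\Z_p}(Y,Y^{\Z_p})$ vanishes in large degrees. By Leray--Hirsch it contains $H^*_{\Sone}(Y,Y^{\Z_p})$, which is therefore $U$-torsion.
\end{proof}

We use two standard facts about the graded principal ideal domain $\K[U]$. A bounded below differential module $\mathbf Q$ that is free as a graded module is homotopically projective. Homotopy classes of maps $\mathbf Q\to\mathbf N$ form a natural extension of $\operatorname{Hom}(H\mathbf Q,H\mathbf N)$ by $\operatorname{Ext}^1(H\mathbf Q,H\mathbf N)$.

\subsection{The choice of the prime}
Call a degree $j$ \emph{good} if $j\equiv n-1\pmod 2$, and \emph{bad} otherwise. For $p$ odd, the \emph{trace} of an involution of a finite dimensional $\K$-vector space will mean the dimension of its $+1$ eigenspace minus that of its $-1$ eigenspace.

\begin{prop}\label{prop:top}
Let $S$ be simply connected, with $H^*(S;\Q)$ generated by one element. There is a prime $p$ with the following properties.
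\begin{enumerate}
\item[(T1)] $H^*(S)=\K[x]/(x^{r+1})$, where $d=\deg x$ is even unless $r=1$.
\item[(T2)] The numbers $\beta_j=\dim H^j(\Lambda)$ and the sums $\sum_{j\le N}(-1)^j\beta_j$ are bounded.
\item[(T3)] Every class of good degree in $H^*(\Lambda)$ lifts to $H^*_{\Sone}(\Lambda)$.
\item[(T4)] For all $k$ in an infinite arithmetic progression of good degrees, $H^k(\Lambda)\ne0$ and the following holds. If $p$ is odd, $R$ has different traces on $H^k(\Lambda)$ and $H^{k-1}(\Lambda)$. If $p=2$, every class in $H^k(\Lambda)$ contains an $R$-invariant cocycle.
\end{enumerate}
\end{prop}

\begin{proof}
Write $H^*(S;\Q)=\Q[x]/(x^{r+1})$. The minimal model of $\Lambda$ \cite{VPS,VPB} gives the following bases of the reduced rational cohomology. Here $m\ge0$, and each barred factor changes sign under $R$.
\begin{itemize}
\item If $n$ is odd: $x\bar x^m$ and $\bar x^{m+1}$, with $\deg\bar x=n-1$.
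\item If $n$ is even: $x^i\bar y^m$ and $x^{i-1}\bar x\bar y^m$ for $1\le i\le r$, with $\deg\bar x=d-1$ and $\deg\bar y=n+d-2$.
\end{itemize}
In both cases the first class has bad degree, and $\Delta$ sends it to a nonzero multiple of the second.

Let $n\ge4$. Choose an odd prime $p\nmid r+1$ such that $H^*(S;\Z_{(p)})=\Z_{(p)}[x]/(x^{r+1})$. The Eilenberg--Moore spectral sequence for $H^*(\Lambda)$ starts from the Hochschild homology of $\K[x]/(x^{r+1})$, which has the same dimensions as over $\Q$. Hence $H^*(\Lambda;\Z)$ has no $p$-torsion, and Betti numbers and traces mod $p$ are the rational ones. This gives (T1) and (T2).

For (T4), take $k=(m+1)(n-1)$ if $n$ is odd, and $k=m(n+d-2)+n-1$ if $n$ is even. Then $H^k(\Lambda)$ is one dimensional, and $H^{k-1}(\Lambda)=0$ unless $d=2$. If $d=2$, then $r\ge2$, and the two spaces are spanned by $x^{r-1}\bar x\bar y^m$ and $x^{r-1}\bar y^m$, which have opposite signs.

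Let $n\le3$. We may replace $S$ by the round sphere, to which it is homotopy equivalent, and we take $p=2$. The nonconstant critical manifolds of the energy are copies of the unit tangent bundle, of indices $k=(2m-1)(n-1)$, $m\ge1$. The energy is perfect over $\Z$ and over $\K$ \cite{Zil}. This gives (T2), and shows that $H^*(\Lambda;\Z)$ has no torsion in bad degrees.

The involution $R$ acts freely on these critical manifolds. So the Thom class of the $m$-th negative bundle is defined on a sublevel of $\Lambda/R$. It extends to $\Lambda/R$, because later cells have dimension at least $k+2$. Call $b_m\in H^k(\Lambda)$ its pull-back. If $n=3$, then $b_m$ spans $H^k(\Lambda)$. If $n=2$ and $m\ge2$, then $H^k(\Lambda)$ is spanned by $b_m$ and $b_{m-1}\cup\mathrm{ev}_0^*x$, and the evaluation $\mathrm{ev}_0$ factors through $\Lambda/R$. This proves (T4).

In all cases $H^*(\Lambda;\Z_{(p)})$ is torsion free in bad degrees, so $\Delta$ is injective on the reduced cohomology in those degrees. Since $\Delta^2=0$, it vanishes in good degrees. Thus the page $E_3$ of the spectral sequence for the reduced equivariant cohomology over $\Z_{(p)}$ lies in good degrees, and all classes of good degree lift. Finally, every mod $p$ class of good degree comes from a class over $\Z_{(p)}$, because the next group is torsion free. This is (T3).
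\end{proof}

\section{The variational setup}\label{sec:var}

\subsection{A family of Finsler metrics}
Let $(M,g)$ be globally hyperbolic, with a complete timelike Killing field $\mathcal Y$ and a compact Cauchy surface. Then $M=S\times\R$ with spacelike slices, and $\mathcal Y=\partial_T$ for the coordinate $T$ of $\R$ (see \cite[Section~5.2]{BMP}). Thus
\[g=|\cdot|^2-\rho^{-1}(dT+\theta)^2,\]
where $|\cdot|$ is a Riemannian norm on $S$, $\rho$ is a positive function, and $\theta$ is a one-form with $\theta(v)^2<\rho|v|^2$ for $v\ne0$. For $c\in\R$, consider the Randers metric
\begin{equation}\label{eq:randers}
F_c(v)=\sqrt{1+c^2\rho}\;|v|-c\,\theta(v).
\end{equation}
If $c_*$ is large, then for all $v\ne0$ and $c\in J=[-c_*,c_*]$,
\begin{equation}\label{eq:family}
F_{-c}(v)=F_c(-v),\qquad\partial_c^2F_c(v)>0,\qquad\partial_cF_c(v)\big|_{c=c_*}>0.
\end{equation}
From now on, $(F_c)_{c\in J}$ is any smooth family of Finsler metrics satisfying \eqref{eq:family}. Another example is $F_c=\sqrt{1+c^2}\,F$, with $F$ reversible. Put
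\[\mathcal L_c(\gamma)=\int_0^1F_c(\dot\gamma)\,ds,\qquad E_c(\gamma)=\int_0^1F_c(\dot\gamma)^2\,ds,\qquad f(\gamma)=\min_{c\in J}\sqrt{E_c(\gamma)}.\]
Then $f$ is invariant under $\Sone$ and $R$, and $f(\gamma^{(N)})=Nf(\gamma)$.

For nonconstant $\gamma$, the minimum is attained at a unique interior point $c(\gamma)$, which is locally Lipschitz in $\gamma$. Hence, away from the constants, $f^2$ has the locally Lipschitz differential $dE_{c(\gamma)}$. It satisfies the Palais--Smale condition at positive levels, because the $E_c$ do \cite{Mer} and $J$ is compact. The nonconstant critical points of $f$ are the closed $F_c$-geodesics $\gamma$ with $\partial_c\mathcal L_c(\gamma)=0$. Their $\Sone$-orbits will be called \emph{critical circles}. No critical circle is $R$-invariant, since a geodesic has nonzero speed.

\begin{lem}\label{lem:corr}
For the family \eqref{eq:randers}, the pairs $\{\Gamma,R\Gamma\}$ of prime critical circles give pairwise geometrically distinct closed geodesics of $(M,g)$.
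\end{lem}

\begin{proof}
Along a unit spacelike geodesic $(\gamma,T)$, the quantity $c=\rho^{-1}(\dot T+\theta(\dot\gamma))$ is constant. The curve $\gamma$ is an extremal of energy $\frac12$ of the reduced Lagrangian $\frac12|v|^2-c\theta(v)+\frac12c^2\rho$. By the Maupertuis principle, these extremals are the $F_c$-geodesics, parametrized so that $|\dot\gamma|^2=1+c^2\rho$. Conversely, each of them lifts to a geodesic of $M$, uniquely up to the flow of $\mathcal Y$. Over a period of $\gamma$, the coordinate $T$ increases by
\[\int\big(c\rho-\theta(\dot\gamma)\big)\,ds=\partial_c\mathcal L_c(\gamma).\]
So the lift is closed exactly when $\gamma$ is critical. Geodesics with the same image differ by an affine change of parameter, and the lemma follows.
\end{proof}

\subsection{Sublevels and local invariants}
For $t>0$ and a compact interval $I\subset J$, set
\[\Lambda^c_t=\{E_c<t^2\},\qquad\Lambda^I_t=\bigcup_{c\in I}\Lambda^c_t,\qquad X_t=\Lambda^J_t=\{f<t\}.\]
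By convexity, $\{c:\gamma\in\Lambda^c_t\}$ is an interval for each $\gamma$. Hence, if $J$ is divided into consecutive intervals, $X_t$ is the union of a chain of open sets $\Lambda^I_t$, glued along the sets $\Lambda_t^c$ at the division points. Note that $(\Lambda^I_t)'=\Lambda^I_{t/p}$.

\emph{From here to the end of the proof of Proposition~\ref{prop:main}, we assume that $S$ and $p$ are as in Proposition~\ref{prop:top}, and that $f$ has only finitely many prime critical circles.}

The critical values are then discrete. Let $\Gamma_t$ be the union of the critical circles at level $t$. A \emph{cut} at level $t$ is a set $X_t\cup\Gamma$, where $\Gamma\subset\Gamma_t$ is a union of circles, possibly empty. If $Y$ is a cut at level $t$, then $Y'$ is a cut at level $t/p$. By the deformation lemmas (see \cite{Cha}), $X_t\cup\Gamma_t\to X_{t+\varepsilon}$ is a homology equivalence for small $\varepsilon$. By excision, $H^*(X_t\cup\Gamma,X_t)$ is the direct sum of the \emph{local invariants} of the circles in $\Gamma$.

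\begin{lem}\label{lem:morse}
\begin{enumerate}
\item[(a)] The local invariants of the critical circles with level in $[t,t+1]$ have total dimension bounded independently of $t$.
\item[(b)] For $Y=\Lambda^I_t$, and for every cut $Y$, the map $\varphi$ becomes a quasi-isomorphism when $U$ is inverted.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\Lambda^I_t$ is equivariantly homotopy equivalent to $\{(\gamma,c):c\in I,\ \gamma\in\Lambda^c_t\}$, since the fibers of the projection are intervals. Replace $\gamma$ by the broken $F_c$-geodesic with $N$ vertices, where $N$ is a large multiple of $p$. This retracts the latter set $\Z_p$-equivariantly onto an open subset of $S^N\times I$. Lemma~\ref{lem:loc} now gives (b) for $\Lambda^I_t$. For a cut, use that $H^*_{\Sone}(X_t\cup\Gamma,X_t)$ is a direct summand of $H^*_{\Sone}(X_{t+\varepsilon},X_t)$, compatibly with the fixed sets.

Part (a) is the argument of \cite{GM}. The number of circles in question is bounded, so it suffices to bound the local invariants of the iterates of one prime critical point $\gamma$. Compute the invariant of $\gamma^{(m)}$ in $S^{mN_0}\times J$, with $N_0$ fixed and large. There the energy is smooth near the critical circle, and $\Z_m$ acts, fixing this circle and the coordinate $c$.

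A nontrivial character of $\Z_m$ occurs in the kernel of the Hessian only if it is an eigenvalue of the linearized Poincar\'e map of the $F_{c(\gamma)}$-geodesic $\gamma$. Let $q$ be a common multiple of the orders of the roots of unity among these eigenvalues, and let $m'=\gcd(m,q)$. Then $\Z_{m/m'}$ acts trivially on the kernel. By the equivariant splitting lemma, a characteristic submanifold for $\gamma^{(m)}$ lies in the fixed set of $\Z_{m/m'}$, and it is characteristic for $\gamma^{(m')}$. By the Thom isomorphism, the invariant of $\gamma^{(m)}$ is a shift of that of $\gamma^{(m')}$, with coefficients possibly twisted by a sign along the circle. These are finitely many spaces, each of finite dimension.
\end{proof}

\section{Length estimates}\label{sec:length}

The letters $C$ and $D$ denote constants that may be increased from line to line. They never depend on the degree, the level or the parameter $c$.

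An increasing family $(Y_t)$ of subspaces exhausting $Y$ is \emph{resonant with slope $\mu>0$} if, for some $D$:
\begin{enumerate}
\item[(R1)] $H_j(Y_t)\to H_j(Y_{t+D})$ is zero for $j\mu\ge t+D$;
\item[(R2)] $H_j(Y,Y_t)\to H_j(Y,Y_{t+D})$ is zero for $j\mu\le t$.
\end{enumerate}
By the exact sequence of the pair, this is equivalent, after a change of $D$, to:
\begin{enumerate}
\item[(R3)] a class in $H_j(Y_t)$ that vanishes in $Y$ vanishes in $Y_{t+D}$; and $H_j(Y_t)\to H_j(Y)$ is zero for $j\mu\ge t+D$ and onto for $j\mu\le t-D$.
\end{enumerate}
The first part of (R3) says, dually, that a cohomology class of $Y_t$ which extends to $Y_{t+D}$ extends to $Y$.

\subsection{Based loops}
Fix $c$. Let $\Omega$ be the based loop space of $S$, and let $\Omega_t=\{\mathcal L_c<t\}\subset\Omega$. We identify paths between two fixed points with loops by means of fixed arcs. This changes lengths by a bounded amount. The following lemma goes back to \cite{NR}; see also \cite{BMW}.

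\begin{lem}\label{lem:fixed}
For each $j$ there is $D_j$, independent of $c$ and $t$, such that a class in $H_j(\Omega_t)$ vanishing in $\Omega$ vanishes in $\Omega_{t+D_j}$.
\end{lem}

\begin{proof}
The space $\Omega$ has a CW model with finite skeleta, and $\Omega_a$ can be deformed into a compact set of broken geodesics. Hence, for all $i$ and $a$, there is $a'$ such that $\pi_i(\Omega,\Omega_a)\to\pi_i(\Omega,\Omega_{a'})$ is trivial. We can take $a'$ independent of $c$, since the $F_c$ are uniformly equivalent.

Consider a family of paths issuing from the base point, parametrized by a finite complex of dimension at most $j+2$. Subdivide until the endpoints over each simplex lie in a small convex ball. By induction on skeleta, the family can be deformed, without moving endpoints, to paths of length less than some $D_j$ that does not depend on the family. A subcomplex of constant paths can be kept fixed.

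Now let a family of loops $(\gamma_k)_{k\in K}$, with $\dim K\le j+1$, carry the given cycle and a filling of it. Apply the above to the paths $\gamma_k|_{[0,s]}$, obtaining short paths $\alpha_{k,s}$. The loops $\alpha_{k,s}\cdot\gamma_k|_{[s,1]}$ deform the whole family into $\Omega_{D_j}$, and they raise lengths by less than $D_j$.
\end{proof}

\begin{prop}\label{prop:based}
The family $(\Omega_t)$ is resonant, with $D$ independent of $c$. Its slope $\mu(c)$ is a positive, continuous and even function of $c$.
\end{prop}

\begin{proof}
Put $(\nu,e)=(n-1,0)$ if $r=1$, and $(\nu,e)=(n+d-2,d-1)$ if $r\ge2$. By (T1), the Eilenberg--Moore spectral sequence for $\Omega$ collapses for degree reasons. So $H_j(\Omega)$ is one dimensional for $j\equiv0,e\pmod\nu$, and zero otherwise. Let $z_j$ be a generator, and let $\kappa_j$ be the infimum of the levels at which it is represented. We write $*$ for the Pontryagin product.

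\smallskip
\emph{Step 1.} Let $N>0$ be a multiple of $\nu$, and let $q=N+1-n=N-\nu+e$. Represent $z_N$ at level $\kappa_N+1$. We claim that for $j\ge N$ and $\xi\in H_j(\Omega_t)$ there is
\begin{equation}\label{eq:divide}
\xi'\in H_{j-N}(\Omega_{t-\kappa_q+C})\quad\text{with}\quad\xi=z_N*\xi'\ \text{ in }H_j(\Omega).
\end{equation}
We also claim that, if $\kappa_N-\kappa_q$ is bounded above independently of $N$ and $c$, the equality holds already in $H_j(\Omega_{t+C})$.

Take four distinct points $o_0,\dots,o_3$. View $z_N$ as a class of paths $\eta$ from $o_0$ to $o_1$, and $\xi$ as a class of paths $\zeta$ from $o_2$ to $o_3$. Let $W$ be the space of quadruples $(\eta,\zeta,s,u)$, where $\eta$ and $\zeta$ lie in the respective sublevels and $(s,u)\in[0,1]^2$. Let $\partial W$ be the part over the boundary of the square. Let $O\subset W$ be the open set where $\eta(s)$ and $\zeta(u)$ are $\varepsilon$-close, with $\varepsilon$ so small that $O$ misses the corners. On $O$ define the paths
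\[\mathrm{test}=\zeta|_{[0,u]}\cdot\eta|_{[s,1]},\qquad\mathrm{out}=\eta|_{[0,s]}\cdot\zeta|_{[u,1]},\]
with a short geodesic inserted at each junction. Their lengths add up to less than $t+\kappa_N+C$.

A generator $\psi$ of $H^q$ of the space of paths from $o_2$ to $o_1$ lifts to a class relative to the paths of length less than $l=\kappa_q-C$. Multiply $\mathrm{test}^*\psi$ by the pull-back of the Thom class of the diagonal under $(\eta(s),\zeta(u))$. We get a class of degree $N+1$, supported in the closed set
\[\{\eta(s)=\zeta(u),\ \mathcal L_c(\mathrm{test})\ge l\}.\]
Let $O'\subset O$ be the neighborhood of this set where $\mathcal L_c(\mathrm{test})>l-1$. Capping with $z_N\times\xi\times[0,1]^2$ gives a class in $H_{j+1}(O',O'\cap\partial W)$. Its boundary is a sum of four classes, one for each side of the square. Their images under $\mathrm{out}$ add up to zero in $H_j(\Omega_{t+\kappa_N-\kappa_q+C})$. We compute them.

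On the side $s=1$, the test and the Thom class depend only on $(\zeta,u)$. The contribution is $\pm z_N*\xi'$, with $\xi'$ of the degree and level stated in \eqref{eq:divide}.

On the side $u=1$, the Thom class and $\mathrm{out}$ depend only on $(\eta,s)$. Capping first with the Thom class leaves a class of degree $q$ in these variables, which is carried by a complex of dimension $q$. The contribution factors through $H_j$ of an open subset of this complex, and vanishes because $j>q$. The side $s=0$ contributes zero in the same way, because $j>j+1-n$.

On the side $u=0$, the contribution is $w*\xi$, where $w$ is a $0$-cycle of paths of length less than $\kappa_N-\kappa_q+C$. To compute its augmentation, let $P$ be the contractible space of paths ending at $o_1$, and let $P^*$ consist of those that do not start at $o_2$. The map $(\eta,s)\mapsto\eta|_{[s,1]}$ sends $z_N\times[0,1]$ to a class $\bar z\in H_{N+1}(P,P^*)\cong H_q(\Omega)$, and the augmentation of $w$ is $\pm\langle\psi,\bar z\rangle$. The boundary of $\bar z$ is the image of $\pm z_N$ in $H_N(P^*)$. In the Serre spectral sequence of $P^*\to S\setminus\{o_2\}$, this class could only be killed from $H_{id}(S)\otimes H_{N+1-id}(\Omega)$ with $0<i<r$. These groups vanish, since $q<N+1-id<N$. So the augmentation of $w$ is nonzero. Both claims follow; for the second we use Lemma~\ref{lem:fixed} in degree $0$.

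\smallskip
\emph{Step 2.} By \eqref{eq:divide} and a dimension count, multiplication by $z_N$ is a bijection $H_j(\Omega)\to H_{j+N}(\Omega)$ for all $j\ge0$. Hence $\kappa_{N+j}\le\kappa_N+\kappa_j$.

If $r\ge2$, let $y\in H^e(\Omega)$ be dual to $z_e$. It is primitive, and $H_{N-e}(\Omega)=0$, so $y\cap(z_N*z_e)=\pm z_N$. Cap products do not raise levels. Thus, in all cases,
\[\kappa_N\le\kappa_{N+e}\le\kappa_N+C,\qquad\kappa_N\le\kappa_{N-\nu}+C\le\kappa_q+C.\]
So the second claim of Step~1 applies.

Applying \eqref{eq:divide} to $z_{N+N'}$, where $\nu$ divides $N'$, gives $\kappa_{N+N'}\ge\kappa_N+\kappa_{N'}-C$. Together with subadditivity, this yields a number $\mu(c)$ with $|\kappa_j-j\mu(c)|\le C$ whenever $z_j$ is defined.

Suppose that $\xi\in H_j(\Omega_t)$ vanishes in $\Omega$. If $j<\nu$, use Lemma~\ref{lem:fixed}. Otherwise apply Step~1 with $0\le j-N<\nu$. Then $\xi'$ vanishes in $\Omega$, hence at level $t-\kappa_q+C$ by Lemma~\ref{lem:fixed}. So $\xi$ vanishes at level $t+C$, and (R3) is proved.

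Broken geodesics show that $\Omega_t$ has no homology in degrees above $C(t+1)$, so $\mu(c)>0$. The inequality $F_c\le\lambda F_{c'}$ implies $\mu(c)\le\lambda\mu(c')$, so $\mu$ is continuous. Reversal of loops shows that $\mu$ is even.
\end{proof}

\subsection{Free loops}

\begin{prop}\label{prop:free}
The family $(\Lambda^c_t)$ is resonant with slope $\mu(c)$, with $D$ independent of $c$. Moreover, $D$ can be chosen so that the following restriction maps vanish:
\begin{align}
H^j\mathbf C(\Lambda,\Lambda^c_{t+D})&\to H^j\mathbf C(\Lambda,\Lambda^c_t)&&\text{for }j\mu(c)\le t,\label{eq:low}\\
H^j\check{\mathbf C}(\Lambda^c_{t+D})&\to H^j\check{\mathbf C}(\Lambda^c_t)&&\text{for }j\mu(c)\ge t+D.\label{eq:high}
\end{align}
\end{prop}

\begin{proof}
We may replace $\Lambda^c_t$ by $\{\mathcal L_c<t\}$. Indeed, the inclusion is a weak equivalence, as one sees by passing to broken geodesics and reparametrizing.

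Let $G=\Z_m$ with $m=1$ or $m=p$. For a filtered chain complex $(K_t)$ of $\K[G]$-modules, consider two assertions. The first is the analogue of \eqref{eq:low} for the hypercohomology of $G$ with coefficients in the dual of $K_\infty/K_t$. The second is the analogue of \eqref{eq:high} for the hyperhomology of $G$, graded cohomologically, with coefficients in the dual of $K_t$.

Take for $K_t$ the chains of the sublevels. For $m=1$ these assertions are (R2) and (R1). For $m=p$ they imply \eqref{eq:low} and \eqref{eq:high}: by Leray--Hirsch, the groups there are natural summands of the groups just described, up to a fixed shift of degree. Up to a change of $D$, both assertions are preserved by extensions, by shifts of degree, by induction from the trivial group, and by equivalences that change levels by a bounded amount.

Cover $S$ by finitely many small convex balls, and apply the Mayer--Vietoris resolution at each of the times $i/m$. We obtain a finite $G$-invariant filtration. Its quotients are shifted sums of chain complexes of spaces of loops with $\gamma(i/m)\in V_i$, where each $V_i$ is a nonempty intersection of balls. Such a space is equivalent to $\Omega^m$, filtered by the sum of the lengths, by maps and homotopies that change lengths by a bounded amount. The group $G$ permutes the tuples $(V_i)$ freely, except for the constant tuples, and for these the equivalence is equivariant. So it suffices to treat $\Omega^m$, with the cyclic action and without it.

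The shuffle map $C_*(\Omega)^{\otimes m}\to C_*(\Omega^m)$ is an equivariant filtered quasi-isomorphism. Round the levels to integers. By Proposition~\ref{prop:based} and the normal form of filtered complexes, $C_*(\Omega)$ is filtered homotopy equivalent to a direct sum of two kinds of complexes:
\begin{itemize}
\item the generators $z_j$, at levels within $C$ of $j\mu(c)$;
\item acyclic complexes with two generators, whose levels differ by at most $C$.
\end{itemize}
Expand the $m$-th tensor power. A term with an acyclic factor is zero below some level and acyclic from $mC$ above that level. On the sum of these terms, the maps in question therefore factor through acyclic complexes. The other terms are single generators, whose level is within $mC$ of $\mu(c)$ times the degree. For them both assertions hold for degree reasons.
\end{proof}

\subsection{Varying the parameter}

\begin{lem}\label{lem:interval}
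Let $I\subset J$ be a compact interval and $\mu_I=\min_I\mu$. Then $(\Lambda^I_t)$ satisfies \textup{(R1)} with slope $\mu_I$. If all sublevel sets of $\mu|_I$ are connected, it is resonant with slope $\mu_I$.
\end{lem}

\begin{proof}
We may assume that $t$ is large. Subdivide $I$ by points $e_0<e_1<\dots$ with gaps at most $1/t$. For levels $s\le2t$, the sets $\Lambda^I_s$ and $Y_s=\bigcup_l\Lambda_s^{e_l}$ contain each other up to a bounded change of level. The same holds for $\Lambda_s^{e_l}$ and $Y_{s,l}=\Lambda_s^{e_l}\cap\Lambda_s^{e_{l+1}}$. There is a Mayer--Vietoris sequence
\[\bigoplus_lH_j(Y_{s,l})\to\bigoplus_lH_j(\Lambda_s^{e_l})\to H_j(Y_s)\to\bigoplus_lH_{j-1}(Y_{s,l})\to\bigoplus_lH_{j-1}(\Lambda^{e_l}_s).\]
The last map becomes injective if every space is replaced by $\Lambda$. So the boundary components of a class $\xi\in H_j(\Lambda^I_t)$ vanish in $\Lambda$. By Proposition~\ref{prop:free}, they vanish after a bounded increase of the level. Then $\xi=\sum\xi_l$ with $\xi_l\in H_j(\Lambda_s^{e_l})$. After another bounded increase we may drop all $\xi_l$ with $j\mu(e_l)\ge t+C$. This proves (R1).

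Under the connectedness hypothesis, the remaining indices $l$ are consecutive. After a third increase, the sets $Y_{s,l}$ between them carry all of $H_j(\Lambda)$. If $\xi$ vanishes in $\Lambda$, we can therefore use the first map of the sequence to make each $\xi_l$ vanish in $\Lambda$. A last increase kills all the $\xi_l$. The surjectivity in (R3) follows by considering a minimum point of $\mu|_I$.
\end{proof}

\begin{lem}\label{lem:tame}
The function $\mu$ is piecewise monotone.
\end{lem}

\begin{proof}
Call $I=[c',c'']$ a \emph{valley} if $\mu_I<\min\{\mu(c'),\mu(c'')\}$. It suffices to bound the size $m$ of a family of valleys with disjoint interiors. Let $j$ be large, and let $0\ne\xi\in H^j(\Lambda)$.

For one of the valleys, put $t=j\mu_I+D$. The class $\xi$ vanishes on $\Lambda_t^{c'}$ and $\Lambda_t^{c''}$. By Mayer--Vietoris, there is $\xi_I\in H^j(X_t)$ that equals $\xi$ on $\Lambda_t^I$ and vanishes on the two sets corresponding to the rest of $J$. At level $t-2D$, the class $\xi$ vanishes on $\Lambda^I_{t-2D}$ too, by Lemma~\ref{lem:interval}. So there $\xi_I$ comes from classes of degree $j-1$ on the two gluing sets. By (R1), it vanishes on $X_{t-3D}$.

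The classes $\xi_I$ of valleys with the same minimum are linearly independent, as one sees by restricting to the minimum points. For valleys with different minima, the ranges $[t-3D,t]$ are disjoint. Hence the local invariants at levels below $j\max\mu+D$ have total dimension at least $m$ in degree $j$. Sum this over the large $j\le N$ in the progression of (T4), and let $N\to\infty$. Lemma~\ref{lem:morse}(a) then bounds $m$.
\end{proof}

\section{A counting function and its iteration inequality}\label{sec:count}

\subsection{Regluing the sublevels}
Let $c_1<\dots<c_m$ be the midpoints of the maximal intervals, possibly reduced to points, on which $\mu$ is constant and has an interior local maximum, with smaller values nearby on both sides. They divide $J$ into intervals $I_0,\dots,I_m$. On each $I_i$ the sublevel sets of $\mu$ are connected, and $\mu(c_i)>\mu_{I_{i-1}},\mu_{I_i}$.

Call the intervals $I_i$ and the points $c_i$ the \emph{pieces}. For each piece $v$, the family $(\Lambda^v_t)$ is resonant with slope $\mu_v=\min_v\mu$. The symmetry $c\mapsto-c$ fixes exactly one piece, which we call \emph{central}. An \emph{edge} is a pair $(I_i,c_i)$ or $(I_{i-1},c_i)$. The symmetry permutes the edges freely.

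For $t\le\infty$, with $\Lambda^v_\infty=\Lambda$, put
\[\mathcal A_t=\bigoplus_{i=0}^mC^*(\Lambda_t^{I_i}),\qquad\mathcal Z_t=\bigoplus_{i=1}^mC^*(\Lambda_t^{c_i}),\qquad\mathcal Q_t=\ker(\mathcal A_\infty\to\mathcal A_t).\]
Let $\partial:\mathcal A_t\to\mathcal Z_t$ be given by $(\partial u)_i=u_i-u_{i-1}$. It is $R$-equivariant if the natural action on $\mathcal Z_t$ is multiplied by $-1$. For a chain map $\phi$, let $\Fib(\phi)$ be the complex of pairs $(u,z)$ with differential $(du,\phi u-dz)$. By Mayer--Vietoris, $C^*(X_t)\to\Fib(\partial)$ is a quasi-isomorphism.

We now alter $\partial$, within a range of levels, so that it vanishes on global classes. If $m=0$, as happens for a single reversible metric, nothing has to be done, and $\mathcal P(Y)$ below is quasi-isomorphic to $C^*(Y)$.

Consider an edge. Let $c''$ be its point, and let $c'$ be a minimum point of $\mu$ in its interval. Put
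\[Q_a=C^*(\Lambda,\Lambda_a^{c'}),\qquad Z_b=C^*(\Lambda_b^{c''}).\]
Fix $\lambda>1$ with $\lambda\mu(c')<\mu(c'')$ for all edges. A \emph{window} is a pair $t_0\le a<b\le\lambda a$, where $t_0$ is a large constant. Then $a/\mu(c')-b/\mu(c'')$ is large. By (R1) and (R2), any chain map $Q_{a-D}\to Z_{b+D}$ of degree $0$ or $-1$ induces a map $Q_a\to Z_b$ that is zero in cohomology, hence null-homotopic.

In particular, the restriction map $Q_a\to Z_b$ has a null-homotopy. Call a null-homotopy \emph{standard} if it is induced from one on $(a-D,b+D)$. Standard null-homotopies exist, any two differ by a null-homotopic chain map, and they stay standard when the window is shrunk.

Choose one for each edge, extend it linearly to $C^*(\Lambda)$, and add these maps with the signs of $\partial$. We obtain $h:\mathcal A_\infty\to\mathcal Z_b$ of degree $-1$ such that
\[\partial_h:=dh+hd\quad\text{coincides with $\partial$ on }\mathcal Q_a.\]
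We can make $h$ equivariant for $R$, by choosing on half of the edges and transporting to the others. For $a\le t\le b$, the map $\partial_h$ descends to $\mathcal A_t\to\mathcal Z_t$. Define
\[\mathcal P_t=\Fib(\partial_h:\mathcal A_t\to\mathcal Z_t).\]
There are chain maps
\begin{align}
\mathcal A_\infty\oplus\mathcal Z_\infty[-1]&\to\mathcal P_t,&(u,z)&\mapsto(u,z+hu),\label{eq:global}\\
C^*(X_b,X_a)&\to\mathcal P_b,&u&\mapsto\big((u|_{\Lambda_b^{I_i}})_i,0\big).\label{eq:window}
\end{align}

For a cut $Y$ at a level in $[a,b)$, let $\mathcal P(Y)$ be the mapping cone of $C^*(X_b,Y)\to\mathcal P_b$, and let $V(Y)$ be its cohomology. The kernel of $\mathcal P_b\to\mathcal P_t$ involves only $\partial$, so Mayer--Vietoris gives $V(X_t)=H(\mathcal P_t)$. For cuts $Y_1\subset Y_2$ there is a natural exact sequence
\begin{equation}\label{eq:les}
H^j(Y_2,Y_1)\to V^j(Y_2)\to V^j(Y_1)\to H^{j+1}(Y_2,Y_1).
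\end{equation}

The source of \eqref{eq:global} has cohomology $\mathcal H=\bigoplus_v\mathcal H_v$. Here $\mathcal H_v$ is a copy of $H^*(\Lambda)$, shifted up by one degree if $v$ is a point. Let $L\subset\mathcal H$ be spanned by the classes whose degree in $H^*(\Lambda)$ is good, and let $L(Y)$ be its image in $V(Y)$. Our counting function is
\[\Phi(Y)=\dim V(Y)-2\dim L(Y).\]
These dimensions are finite, by Lemma~\ref{lem:bounded} below and \eqref{eq:les}.

The number $\Phi(Y)$ does not depend on the choices. For two choices we have
\begin{equation}\label{eq:compare}
h_1-h_2=d\chi-\chi d+\omega,
\end{equation}
where $\omega$ vanishes on $\mathcal Q_a$. The map $(u,z)\mapsto(u,z+\omega u)$ is then an isomorphism between the two complexes $\mathcal P_b$. It commutes with \eqref{eq:window}, and with \eqref{eq:global} up to homotopy. Shrinking the window changes $\mathcal P(Y)$ by a quasi-isomorphism. So $\Phi$ is defined for all cuts of large level.

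\subsection{Boundedness}

\begin{lem}\label{lem:bounded}
There are constants $C,D$ such that, for every window and every $t\in[a+D,b-D]$:
\begin{enumerate}
\item[(a)] the cokernel of $\mathcal H\to V(X_t)$ has dimension at most $C$;
\item[(b)] the copy of $H^j(\Lambda)$ in $\mathcal H_v$ maps to zero if $j\mu_v\ge t+D$;
\item[(c)] the sum of the copies with $j\mu_v\le t-D$ maps injectively.
\end{enumerate}
Consequently $\Phi(X_t)$ is bounded above for large $t$.
\end{lem}

\begin{proof}
Let $D_0$ be a resonance constant for all the pieces. We use the exact sequence
\[H^{j-1}(\mathcal A_t)\xrightarrow{\partial_h}H^{j-1}(\mathcal Z_t)\to V^j(X_t)\to H^j(\mathcal A_t).\]

(a) Take a class in $V(X_{t+2D_0})$. At level $t+D_0$, its $\mathcal A$-component is global. After subtracting a class from $\mathcal H$, it comes from $H(\mathcal Z_{t+D_0})$, and so it is global at level $t$. By \eqref{eq:les}, the cokernel has dimension at most $\dim H^*(X_{t+2D_0},X_t)$. This is bounded by Lemma~\ref{lem:morse}.

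(b) If $v$ is a point, this is (R3). If $v$ is an interval, its summand in \eqref{eq:global} maps into the subcomplex formed by $v$ and the adjacent points. For $D$ large, the class vanishes on $\Lambda^v_{t+D_0}$, so at that level it comes from classes of degree $j-1$ at the adjacent points. These points have larger slopes, so those classes vanish at level $t$ by (R1).

(c) Suppose that a class $(u,z)$ in the stated range maps to zero. Then $u=0$ by (R3). Hence $z=\partial_hu'$ at level $t$, for some $u'\in H(\mathcal A_t)$. At level $t-D_0$ the class $u'$ is global, and $\partial_h$ is null-homotopic on $\mathcal A_\infty$. So $z$ vanishes at level $t-D_0$, and $z=0$.

Finally, (a), (b) and (c) give
\[\Phi(X_t)\le C+\sum_v\bigg(\sum_{j\mu_v<t+D}\beta_j\;-\;2\sum_{j\mu_v\le t-D,\ j\text{ good}}\beta_j\bigg),\]
which is bounded by (T2).
\end{proof}

\subsection{Iteration}
We write $\mathbf Q_a$, $\mathbf Z_b$, $\check{\mathbf Z}_b$ for the equivariant versions of the complexes of an edge.

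\begin{lem}\label{lem:lift}
Let $h:Q_a\to Z_b$ be a null-homotopy of the restriction map, on a window $(a,b)$. Then the restriction map $\mathbf Q_{pa+2D}\to\mathbf Z_{pb-2D}$ has a $\K[U]$-linear null-homotopy $\mathbf h$ such that the chain map $\varphi\mathbf h-h\varphi$ is null-homotopic once $U$ is inverted.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:morse}(b), $\varphi:\mathbf Z_{pb}[U^{-1}]\to Z_b[U^{\pm1}]$ is a quasi-isomorphism, and $\mathbf Q_{pa}$ is homotopically projective. So there is a null-homotopy $\mathbf h_1:\mathbf Q_{pa}\to\mathbf Z_{pb}[U^{-1}]$ of the restriction such that $\varphi\mathbf h_1-h\varphi$ is null-homotopic. Its projection $\pi:\mathbf Q_{pa}\to\check{\mathbf Z}_{pb}$ is a chain map of degree $-1$.

Shrink the window twice, each time by $D$ at both ends. By \eqref{eq:low} and \eqref{eq:high}, there is an integer $k$ such that each shrinking kills $H\mathbf Q$ in degrees $\le k+2$ and $H\check{\mathbf Z}$ in degrees $\ge k$. After the first shrinking, $\pi$ is zero in cohomology, so its homotopy class lies in $\operatorname{Ext}^1$. On $\operatorname{Ext}^1$, the second shrinking factors through
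\[\operatorname{Ext}^1\big(H^{>k+2}\mathbf Q,\ H\check{\mathbf Z}/H^{\ge k}\check{\mathbf Z}\big).\]
The relevant component of this group has internal degree $-2$. It vanishes, because the first module has a free resolution generated in degrees $>k+2$.

Thus $\pi$ becomes null-homotopic. Lift a null-homotopy of $\pi$ to $\mathbf Z_{pb-2D}[U^{-1}]$, and subtract its boundary from $\mathbf h_1$. The result $\mathbf h$ takes values in $\mathbf Z_{pb-2D}$.
\end{proof}

\begin{prop}\label{prop:mono}
For every cut $Y$ of sufficiently large level, $\Phi(Y)\ge\Phi(Y')$.
\end{prop}

\begin{proof}
Take a window that contains the level of $Y'$ with a large margin, and apply Lemma~\ref{lem:lift} to standard null-homotopies on it. Shrink the resulting window once more, so that the reductions of the maps $\mathbf h$ modulo $U$ are standard. Repeat the construction of $\mathcal P(Y)$ with equivariant cochains and with the maps $\mathbf h$. We get a bounded below complex $\mathbf P$ of free $\K[U]$-modules whose reduction is $\mathcal P(Y)$.

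The difference $h\varphi-\varphi\mathbf h$ has the form \eqref{eq:compare} once $U$ is inverted. The formula $(u,z)\mapsto(\varphi u,\varphi z+\omega u)$ therefore induces a chain map
\[\mathbf P[U^{-1}]\to\mathcal P(Y')[U^{\pm1}].\]
It is a quasi-isomorphism, by Lemma~\ref{lem:morse}(b) and the five lemma. On global classes it is given by $\varphi$.

Since $V(Y)$ is finite dimensional, $H\mathbf P$ is a finitely generated $\K[U]$-module. Its rank is $\dim V(Y')$. If it has $\tau$ cyclic torsion summands, then
\[\dim V(Y)=\dim V(Y')+2\tau.\]
Let $\mathbf L\subset H\mathbf P$ be the image of the classes of good degree in the copies of $H^*_{\Sone}(\Lambda)$. Since $U$ has even degree, $\varphi$ sends such classes to polynomials whose coefficients have good degree. Hence $\mathbf L$ has rank at most $\dim L(Y')$. As a submodule of $H\mathbf P$, it has at most $\tau$ cyclic torsion summands. By (T3), the reductions of its generators span $L(Y)$. Therefore
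\[\dim L(Y)\le\dim L(Y')+\tau,\]
and the proposition follows.
\end{proof}

\section{Equivariant Morse theory and the reversal of loops}\label{sec:proof}

\subsection{Attaching one orientation at a time}

\begin{prop}\label{prop:main}
Let $S$ be closed and simply connected, of dimension at least $2$, with $H^*(S;\Q)$ generated by one element. For every family of Finsler metrics satisfying \eqref{eq:family}, the function $f$ has infinitely many prime critical circles.
\end{prop}

\begin{proof}
Suppose not, so that all the preceding results apply.

\smallskip
\emph{Step 1: long intervals.} Consider the half-line of levels where Lemma~\ref{lem:bounded} and Proposition~\ref{prop:mono} hold. There the integer $\Phi(X_t)$ attains a maximum $\Phi^*$. It does so on a short open interval $I$ free of critical values. Applying Proposition~\ref{prop:mono} $K$ times, we get
\begin{equation}\label{eq:rigid}
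\Phi(Y)\ge\Phi^*=\Phi(X_t)\qquad\text{for every cut $Y$ at a level $t\in p^KI$.}
\end{equation}
Taking $K$ large, choose regular values $t_1<t_2$ in $p^KI$ with $t_2-t_1$ as large as we wish. Fix a window containing both with margin $D$, and an $R$-equivariant $h$.

Let $k_0$ be a degree in the progression of (T4) with $t_1<k_0\mu(0)<t_2$. Let $k\in\{k_0,k_0+1\}$ be the degree in $\mathcal H$ of the central copy of $H^{k_0}(\Lambda)$. By Lemma~\ref{lem:bounded}, after excluding a number of values of $k_0$ that is independent of $K$, the following hold for $i=1,2$:
\begin{itemize}
\item the map $\mathcal H^{k-1}\to V^{k-1}(X_{t_i})$ is onto;
\item each piece $v$ is either \emph{visible} at $t_i$, meaning $k\mu_v\le t_i-D$, or \emph{invisible} at $t_i$, meaning $(k-2)\mu_v\ge t_i+D$.
\end{itemize}
For $K$ large such a $k_0$ exists, and we fix it. The central piece has slope $\mu(0)$, so it is invisible at $t_1$ and visible at $t_2$.

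\smallskip
\emph{Step 2: an auxiliary cone.} Let $L_0$ be the part of $L$ of degree at most $N$, where $N\ge k$ is so large that the rest of $L$ vanishes in $V(X_{t_2})$. Choose a linear map $\iota$ assigning to each class of $L_0$ a cocycle that represents it. We can make $\iota$ equivariant in degree $k$. For odd $p$, average. For $p=2$, use (T4) on the central piece; on the other pieces, choose on one of each pair and transport by $R$.

For a cut $Y$ between $X_{t_1}$ and $X_{t_2}$, let $\widetilde V(Y)$ be the cohomology of the cone of $\iota:L_0\to\mathcal P(Y)$. There are exact sequences
\begin{equation}\label{eq:cone}
0\to V^{j-1}(Y)/L^{j-1}(Y)\to\widetilde V^{j-1}(Y)\to\ker\big(L_0^j\to V^j(Y)\big)\to0.
\end{equation}
In particular $\dim\widetilde V(Y)=\Phi(Y)+\dim L_0$. The sequence \eqref{eq:les} holds for $\widetilde V$ as well.

An element of $\widetilde V^{k-1}(Y)$ is a pair $(u,l)$ with $l\in L^k$ and $du=\iota l$, taken modulo the cocycles $u$ whose class lies in $L^{k-1}(Y)$. So, for $R$-invariant $Y$, the space $\widetilde V^{k-1}(Y)$ is a module over the group algebra of $\{1,R\}$. Below, ``free'' refers to this algebra.

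\smallskip
\emph{Step 3: crossing a critical level.} Let $t\in(t_1,t_2)$ be a critical value. No critical circle is $R$-invariant, so $\Gamma_t=\Gamma^+\sqcup\Gamma^-$, where $\Gamma^\pm$ are unions of circles and $R\Gamma^+=\Gamma^-$. Put $W^\pm=H^*(X_t\cup\Gamma^\pm,X_t)$, and let $\delta^\pm:\widetilde V(X_t)\to W^\pm$ be the connecting maps. The connecting map for $X_t\cup\Gamma_t$ is $\delta=(\delta^+,\delta^-)$, with values in $W=W^+\oplus W^-$. By \eqref{eq:rigid},
\begin{align*}
0&\le\Phi(X_t\cup\Gamma^\pm)-\Phi(X_t)=\dim W^\pm-2\rk\delta^\pm,\\
0&=\Phi(X_{t+\varepsilon})-\Phi(X_t)=\dim W^++\dim W^--2\rk\delta.
\end{align*}
Hence $\rk\delta\ge\rk\delta^++\rk\delta^-$, which forces
\[\Img\delta=\Img\delta^+\oplus\Img\delta^-.\]
The maps in the exact sequence
\[W^{k-1}\to\widetilde V^{k-1}(X_{t+\varepsilon})\to\widetilde V^{k-1}(X_t)\to W^k\]
are equivariant, so $\Img\delta$ is $R$-invariant in degrees $k-1$ and $k$. In these degrees $R$ therefore exchanges $\Img\delta^+$ and $\Img\delta^-$. It follows that the middle map has free kernel and free cokernel. Thus the restriction
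\begin{equation}\label{eq:composite}
\widetilde V^{k-1}(X_{t_2})\to\widetilde V^{k-1}(X_{t_1})
\end{equation}
is a composition of maps with free kernels and free cokernels.

\smallskip
\emph{Step 4: the contradiction.} By Lemma~\ref{lem:bounded} and the choice of $k$, the sequence \eqref{eq:cone} for $X_{t_i}$ reads
\[0\to\bigoplus_{v\text{ visible at }t_i}(\mathcal H_v/L_v)^{k-1}\to\widetilde V^{k-1}(X_{t_i})\to N_i\to0,\qquad N_i=\bigoplus_{v\text{ invisible at }t_i}L_v^k,\]
where $L_v=L\cap\mathcal H_v$. The noncentral pieces come in pairs exchanged by $R$, so they contribute free modules. The central piece contributes $H^{k_0}(\Lambda)$ to the right-hand term for $i=1$, and $H^{k_0-1}(\Lambda)$ to the left-hand term for $i=2$. If the central piece is a point, both actions are multiplied by $-1$.

Let $p$ be odd. Free modules have trace zero, so the two sides of \eqref{eq:composite} have the same trace. Then $R$ has the same trace on $H^{k_0}(\Lambda)$ and $H^{k_0-1}(\Lambda)$, contrary to (T4).

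Let $p=2$. Consider the Tate cohomology $\widehat H=\ker(1+R)/\Img(1+R)$, which vanishes on free modules. The map \eqref{eq:composite} and the projection $\widetilde V^{k-1}(X_{t_1})\to N_1$ both induce isomorphisms on $\widehat H$. By (T4), $\widehat H(N_1)=H^{k_0}(\Lambda)\ne0$. But the composition of these two maps factors through $N_2$, which is free. This is again a contradiction.
\end{proof}

\subsection{Conclusion}
We use two results of \cite{BMP}, valid for globally hyperbolic $M$ with a compact Cauchy surface and a complete timelike Killing field.
\begin{enumerate}
\item[(i)] Every free homotopy class contains a closed geodesic \cite[Corollary~5.5]{BMP}.
\item[(ii)] If the Betti numbers of the free loop space over some field satisfy $\limsup_j\beta_j=\infty$, there are infinitely many geometrically distinct closed geodesics \cite[Remark~8.4]{BMP}.
\end{enumerate}

\begin{proof}[Proof of the main theorem]
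Write $M=S\times\R$. In a finite cover, only finitely many geometrically distinct closed geodesics lie over a given one. So we may replace $S$ by any finite cover.

If $\pi_1(M)$ is finite, we may thus assume that $S$ is simply connected. If $H^*(S;\Q)$ is generated by one element, apply Proposition~\ref{prop:main} and Lemma~\ref{lem:corr}. Otherwise the rational Betti numbers of $\Lambda$ are unbounded \cite{VPS}, and (ii) applies.

Now let $\pi_1(M)$ be infinite and $\dim S\le3$. Then a finite cover of $S$ has first Betti number at least $2$, or is a torus bundle over the circle with Anosov monodromy, or is $\Sone\times\mathbb S^2$. For surfaces this is clear. For three-manifolds it follows from geometrization and Agol's theorem on virtual Betti numbers (see \cite{AFW}). Replace $S$ by this cover.

In the first case, (i) gives closed geodesics in infinitely many pairwise nonproportional rational homology classes.

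In the second case, the primitive vectors of the fiber group $\Z^2$ are not proper powers in $\pi_1(S)$. They fall into infinitely many conjugacy classes, because the monodromy preserves a nonzero quadratic form, which is unbounded on them. So (i) applies again.

In the third case, $\Lambda$ has infinitely many components homotopy equivalent to $\Sone\times\Lambda\mathbb S^2$. All its Betti numbers are then infinite, and (ii) applies.
\end{proof}

\begin{proof}[Proof of the Corollary]
Pass to the universal cover. If its rational cohomology is generated by one element, apply Proposition~\ref{prop:main} to $F_c=\sqrt{1+c^2}\,F$; for this family $f^2$ is the energy of $F$. Otherwise use \cite{VPS} and the theorem of Gromoll and Meyer, which holds for Finsler metrics \cite{Mat}.
\end{proof}

\section{Final remarks}\label{sec:final}

\begin{rem}
One expects the Theorem to hold for every fundamental group in every dimension at least three. We have not proved this when $\dim M\ge5$ and $\pi_1(M)$ is infinite. That statement contains the remaining case of the Riemannian problem. Our method needs cohomology of the loop space in arbitrarily large degrees, and an aspherical manifold has none.
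\end{rem}

\begin{rem}
The flat two dimensional cylinder has a single closed geodesic up to equivalence, so the bound $\dim M\ge3$ is necessary. So is the completeness of $\mathcal Y$. On the round sphere $\mathbb S^n$, take a function $u$ with $|du|<1$ that is not constant on any great circle. The region $|T-u|<\varepsilon$ of the product spacetime $\mathbb S^n\times\R$ is globally hyperbolic, with a compact Cauchy surface and the timelike Killing field $\partial_T$. The closed geodesics of the product are the great circles in the slices $T=\mathrm{const}$. For small $\varepsilon$, the region contains none of them.
\end{rem}

\begin{rem}
Lemma~\ref{lem:bounded} and Proposition~\ref{prop:mono} do not use the reversal $R$. They hold for a single nonreversible metric with finitely many closed geodesics, such as a Katok metric. The symmetry is essential only in the proof of Proposition~\ref{prop:main}. For the spheres of dimension $2$ and $3$, the traces in (T4) agree in all large degrees at every odd prime; this is why these two cases require $p=2$.
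\end{rem}

\end{document}
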